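\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

\title{The scaling limit of submonolayer growth in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

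\begin{document}
\maketitle

\begin{abstract}
We study thin-film growth on a two-dimensional substrate. Particles are deposited at random and perform Brownian motions, two particles that meet nucleate an island, and islands are discs that grow by capturing particles. We prove that in the thermodynamic limit, as the ratio $R$ of diffusivity to flux tends to infinity, the history of the islands converges to an ergodic birth-and-growth process. In this process islands grow by harmonic measure and are born at a rate equal to the square of the torsion function. It follows that, at every fixed coverage up to one monolayer, the island density is asymptotic to a constant times $(R\log R)^{-1/3}$, and the normalized island-size and capture-zone distributions converge. These are the one-third law and the dynamic scaling hypothesis of nucleation theory. The limit process starts from the empty plane with infinite birth rate. We prove that it is unique by an energy estimate that rests on the positive definiteness of the Green function.
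\end{abstract}

\section{Introduction}
\label{sec:intro}

Atoms deposited slowly onto a flat crystal diffuse over its surface and gather into islands long before a first layer is complete. Two predictions organize the large literature on this \emph{submonolayer} stage of growth. Both concern the limit in which the ratio $R$ of diffusivity to deposition flux is large and the coverage is fixed. The first is the \emph{one-third law}: if two atoms suffice to start an island, then the density of islands is roughly $R^{-1/3}$. This law is used to extract diffusion constants from micrographs. The second is \emph{dynamic scaling}: the distribution of island sizes, in units of its mean, tends to a limit, as does the distribution of the areas of the Voronoi cells, or \emph{capture zones}, of the islands. For background see~\cite{vsh,etb,edm}.

Georgiou \& Wade~\cite{gw} gave a probabilistic analysis of point islands on an interval. Among the extensions that they proposed are higher-dimensional substrates, the plane being the physically relevant one, and islands whose extent increases with their mass. In this paper we prove both predictions for a planar model with growing islands, in the thermodynamic limit.

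The model has the following informal description. The substrate is a large flat torus, initially empty, and $\eps>0$ is small.
\begin{itemize}
\item \emph{Deposition and diffusion.} Particles arrive as a space-time Poisson process of rate $\lambda$, and move as independent Brownian motions with generator $D\Delta$.
\item \emph{Nucleation.} Two moving particles that come within distance $\eps$ stop and form an island, centred at their midpoint.
\item \emph{Growth.} An island of $k$ particles is a closed disc of area $k\pi\eps^2$ with a fixed centre. A particle that touches an island, or lands on one, is captured. Islands may overlap, and those in contact or near contact share the particles captured at their junction.
\end{itemize}

The results are stated in~\S\ref{sec:results} and compared with earlier work in~\S\ref{sec:discussion}. In~\S\ref{sec:construction} we construct the model and compute the rate at which particles meet. Estimates that are uniform in the volume are obtained in~\S\ref{sec:apriori}, and in~\S\ref{sec:limit} we show that every limit point solves a martingale problem. Uniqueness for that problem, which is the main difficulty, is proved by coupling in~\S\ref{sec:coupling}. The coupling has two ingredients whose proofs are deferred: loss of memory at low coverage (\S\ref{sec:memory}) and stability of growth when islands touch (\S\ref{sec:contact}).

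\section{Main results}
\label{sec:results}

We measure time by coverage, and length in units in which the spacing of islands will be of order one. The torus $\T_L$ has side $L$, and
\begin{equation}
\label{eq:parameters}
\lambda:=\frac{1}{\pi\eps^2},\qquad D:=\frac{2\pi\lambda^2}{\log(1/\eps)},\qquad L\geq \frac1\eps .
\end{equation}
There is no upper bound on $L$, so one may let $L\to\infty$ first. With the particle radius as the unit of length, the ratio of diffusivity to flux is $R=D/\eps^2$. Thus the first two relations in~\eqref{eq:parameters} only fix the units, and $\eps\to0$ means that $R\to\infty$, with $\eps^2\sim(12/(\pi R\log R))^{1/3}$.

Island $j$ has a centre $x_j$, a birth time $\beta_j$, an area $a_j(t)=\pi r_j(t)^2$, and a disc $B_j(t)$. Its \emph{halo} is the concentric disc of radius $2r_j(t)$. Let $K_t$ be the union of the discs with $a_j(t)>0$. To specify the sharing rule, fix a non-increasing $C^2$ function $\psi:[0,\infty)\to[0,1]$ with
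\begin{equation}
\label{eq:psi}
\psi=1\text{ on }[0,1],\qquad \psi=0\text{ on }[2,\infty),\qquad |\psi'|\leq C\psi\log^2(e/\psi).
\end{equation}
The usual cut-offs built from $e^{-1/s}$ qualify, and the support may be $[0,1+\eta]$ with $\eta>0$ as small as we please. A particle captured at $z\in K_t$ joins island $j$ with probability
\[ w_j(z):=\frac{\psi(|z-x_j|/r_j)}{1\vee\sum_i\psi(|z-x_i|/r_i)} .\]
So a particle joins the island that it hits, unless it also lies within $\eta r_i$ of another disc $B_i$.

A \emph{history} is a family $(x_j,\beta_j,a_j)$ of islands in $\R^2$ over the time interval $[0,1]$, such that each bounded set meets finitely many halos. The particle system gives a history by periodic extension. We view histories as point measures on $\R^2$ with marks $(\beta_j,a_j)$, using the Skorokhod topology for $a_j$. Convergence is tested against bounded continuous functions with bounded support in $x$. The pairs $(x_j,\beta_j)$ are the \emph{births}.

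Let $X$ be planar Brownian motion with generator $\Delta$, and $\tau_J$ its hitting time of a closed set $J$. Define the \emph{torsion function} and the \emph{flux measure}
\[ u_J(x):=\E_x\tau_J,\qquad \nu_J(\,\cdot\,):=\int_{\R^2}\Pr_x(X_{\tau_J}\in\cdot\,)\ud x ,\]
and write $u_t,\nu_t$ when $J=K_t$.

\begin{definition}
A \emph{stationary solution} is a random history with translation-invariant law, distinct birth times in $(0,1]$, and $\E\sum_{x_j\in[0,1]^2}(1+a_j(1))<\infty$, such that the following hold.
\begin{itemize}
\item[(G)] The area $a_j$ vanishes on $[0,\beta_j]$, and $a_j(t)=\int_{\beta_j}^t\nu_s(w_j)\ud s>0$ for $t>\beta_j$.
\item[(N)] In the filtration of the history, the births have stochastic intensity $u_t(x)^2\ud x\ud t$.
\end{itemize}
\end{definition}

\begin{theorem}
\label{thm:main}
\begin{itemize}
\item[(i)] There is exactly one law of a stationary solution. It is ergodic under translations and invariant under rotations.
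\item[(ii)] As $\eps\to0$, with any $L=L(\eps)\geq1/\eps$, the history of the particle system converges in distribution to the stationary solution.
\end{itemize}
\end{theorem}

Let $N^\eps(t)$ be the number of islands on $\T_L$ at time $t$, and let $v_j(t)$ be the area of the Voronoi cell of $x_j$ among their centres. Let $\bar a(t)$ and $\bar v(t)$ be the averages of $a_j(t)$ and $v_j(t)$ over these islands.

\begin{theorem}
\label{thm:statistics}
Fix a coverage $t\in(0,1]$, and let $\eps\to0$ with $L\geq1/\eps$.
\begin{itemize}
\item[(i)] In probability, $L^{-2}N^\eps(t)\to\varrho(t):=\int_0^t\E[u_s(0)^2]\ud s\in(0,\infty)$, the expectation being for the stationary solution. That is, with the particle radius as the unit of length, the island density is
\[ (1+o(1))\,\varrho(t)\Bigl(\frac{12}{\pi R\log R}\Bigr)^{1/3}. \]
\item[(ii)] The empirical distribution of the pairs $(a_j(t)/\bar a(t),\,v_j(t)/\bar v(t))$ converges weakly, in probability, to a deterministic law $\mu_t$ on $(0,\infty)^2$ whose marginals have mean one.
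\end{itemize}
\end{theorem}

\section{Discussion}
\label{sec:discussion}

The exponent $1/3$ comes from mean-field rate equations~\cite{vsh}, and a logarithmic correction is predicted by random-walk arguments~\cite{krug,pc}. Dynamic scaling for island growth was studied by Bartelt \& Evans~\cite{be}, and forms for the limit laws were proposed in~\cite{af,mb,pe}. For extended islands the existence of a limiting size distribution at fixed coverage has been supported by simulation~\cite{kem,edm}, and mean-field theory fails to predict its shape~\cite{etb,kem}. Our overlapping discs are counted separately, like the \emph{sub-islands} of~\cite{etb,kem}.

Rigorous results are available for the rate equations themselves~\cite{crw}. The closest result for a particle system is that of Georgiou \& Wade~\cite{gw}. In their one-dimensional model the gaps between islands evolve independently, and the limit is an interval-splitting process. There is no such independence in the plane, and we know of no earlier proof of the one-third law for growing islands, even as an order of magnitude.

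The rules (G) and (N) are a quasi-static version, for circular islands, of the \emph{island dynamics} used in level-set simulations~\cite{ratsch}, where islands are seeded in proportion to the square of the particle density. Theorem~\ref{thm:main} derives that description from particles. The limit is not a Poisson model. While a disc of radius $\rho$ is vacant, $u_t$ dominates its torsion function, so (N) gives
\begin{equation}
\label{eq:void}
\Pr(K_t\cap B(0,\rho)=\emptyset)\leq\exp(-\pi t\rho^6/48).
\end{equation}
For a Boolean model with finite mean grain area the exponent is of order $\rho^2$.

The obstacle to uniqueness is the start. At time $t$ the spacing of islands is about $t^{-1/6}$, so the process passes through infinitely many length scales. At each scale one extra island changes the later births by order one, and Gronwall's inequality is of no use. We exploit the sign of this effect. At low coverage, an extra island at $x$ changes the birth rate at $y$ by approximately a negative multiple of $u_t(x)G_t(x,y)u_t(y)$, where $G_t$ is the Green function of the vacant set. This kernel is positive definite, so the $L^2$ norm of the influence of a birth stays under control as the birth is moved back through the scales.

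Positive definiteness plays a similar role in the spectral gap estimate of Kondratiev, Kuna \& Ohlerich~\cite{kko} for reversible birth-and-death dynamics; see also~\cite{bcdp}. We borrow three further ideas: logarithmic test functions for planar Brownian collisions, as in Hammond \& Rezakhanlou~\cite{hr}; Poisson embedding, as in Br\'emaud \& Massouli\'e~\cite{bm}; and chains of disagreements, as in~\cite{vdbm}.

We do not treat larger nucleation thresholds, fractal islands, or the discontinuous sharing rule $\psi=\one_{[0,1]}$. Nor do we have formulae for $\varrho$ and $\mu_t$.

\section{Construction and potential theory}
\label{sec:construction}

Take a Poisson process of rate $\lambda$ on $\T_L\times[0,\infty)$. Each point carries an independent Brownian path with generator $D\Delta$, its \emph{free path}, and an independent uniform variable on $[0,1]$. A particle follows its free path until it \emph{stops}, by capture or nucleation. On capture the uniform variable selects the island: we divide $[0,1]$ into intervals of lengths $w_j$, the first of which belongs to an island whose disc contains the particle. Simultaneous events, as when a growing disc overtakes particles, are resolved one at a time, captures first, in order of deposition. Finitely many particles arrive in bounded time, so this defines the process.

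Let $\cF_t$ be generated by the points deposited by time $t$, with their whole marks. Then $K_t$ is $\cF_t$-measurable, and later points are independent of $\cF_t$. We use the multivariate Mecke formula~\cite{lp} to compute sums over points. The letters $C,c$ denote positive constants, which may depend on $\psi$ and may change from line to line.

Let $G_J$ be the Green function of $X$ killed on $J$. Dynkin's formula and the symmetry of $G_J$ give
\begin{equation}
\label{eq:flux}
\nu_J(\ph)=\int\ph+\int u_J\Delta\ph,\qquad \ph\in C_c^2 .
\end{equation}
Thus $u_J+|\cdot-x|^2/4$ is subharmonic, and its mean over $\partial B(x,\rho)$ has derivative $\nu_J(B(x,\rho))/(2\pi\rho)$ in $\rho$. A cut-off in~\eqref{eq:flux} gives
\begin{equation}
\label{eq:flux-bound}
\nu_J(B(x,\rho))\leq C\Bigl(\rho^2+\sup_{B(x,2\rho)}u_J\Bigr).
\end{equation}
Since $|X_s-y|^2-4s$ is a martingale,
\begin{equation}
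\label{eq:travel}
\Pr_y(X\text{ leaves }B(y,\rho)\text{ before }\tau_J)\leq4u_J(y)/\rho^2 .
\end{equation}

\begin{lemma}
\label{lem:screening}
There is $c_0>0$ such that, with $g(y):=(1+\log^+(1/|y|))e^{-c_0|y|}$, if $u_J\leq\xi^2$ everywhere then
\[ \E_y\exp\Bigl(c_0\sup_{s\leq\tau_J}|X_s-y|/\xi\Bigr)\leq2,\qquad \E_y\exp(c_0\tau_J/\xi^2)\leq2, \]
\[ G_J(x,y)\leq Cg\Bigl(\frac{y-x}{\xi}\Bigr),\qquad \Pr_y(\tau_{B(x,r)}\leq\tau_J)\leq\frac{Cg((y-x)/\xi)}{\log(e\xi/r)}\quad(r\leq\xi). \]
The same holds on a torus of side at least $20\xi$.
\end{lemma}
\begin{proof}
From any point, $X$ moves distance $4\xi$ before $\tau_J$ with probability at most $1/4$, and $\tau_J>2\xi^2$ with probability at most $1/2$. Iteration gives the first line. Hence $X$ reaches $B(x,2\xi)$ with probability at most $Ce^{-c_0|y-x|/\xi}$, and the number of its passages from $B(x,2\xi)$ to $\partial B(x,6\xi)$ has a geometric tail. On each passage use the explicit Green function and annulus hitting probability for $B(x,6\xi)$.
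\end{proof}

When $u_J\leq\xi^2$ is known only on an open set $O$, we apply the lemma to $J\cup O^{\rm c}$.

Two free paths \emph{meet} when they first come within distance $\eps$. For smooth, compactly supported $\ph\geq0$, let $\cN_J(\ph;s,t)$ be the sum of $\ph$ at the meeting midpoints of all pairs whose older member is deposited in $(s,t]$ and which meet before either free path hits $J$.

\begin{lemma}
\label{lem:pairs}
We have $\E\cN_J(\ph;s,t)=(t-s)I_\eps(J,\ph)$, where $I_\eps$ has the following properties.
\begin{itemize}
\item[(i)] Let $A$ be the $1$-neighbourhood of the support of $\ph$. For fixed $\delta\in(0,1]$, uniformly in $J$ as $\eps\to0$,
\[ I_\eps(J,\ph)\leq\frac{1+o(1)}{\pi\delta^2}\int\!\!\int_{|h|<\delta}\ph(z)u_J(z+\tfrac h2)u_J(z-\tfrac h2)\ud h\ud z+C_\ph\delta^2\sup_A(1+u_J)^2 .\]
\item[(ii)] If $J$ has bounded complement, then $\liminf_{\eps\to0}I_\eps(J,\ph)\geq\int\ph u_J^2$.
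\end{itemize}
\end{lemma}
\begin{proof}
Write $u=u_J$. Run independent copies of $X$ from $x$ and $y$. Let $\sigma$ be their meeting time, $Z$ their midpoint, and $\tau$ the first time that either hits $J$. Integrating over the age and the starting point of the older particle, and symmetrizing, gives
\[ I_\eps=\frac{\lambda^2}{2D}\iint(u(x)+u(y))\,\E_{x,y}[\ph(Z_\sigma);\sigma<\tau]\ud x\ud y,\qquad\frac{\lambda^2}{2D}=\frac{\log(1/\eps)}{4\pi}. \]
Under the initial measure $(u(x)+u(y))\ud x\ud y$, the occupation density of the pair up to $\tau$ is $u(x)u(y)$. Indeed, if $U_s(x)=\int_s^\infty\Pr_x(\tau_J>r)\ud r$, then the density at time $s$ is $-\partial_s[U_s(x)U_s(y)]$.

Put $z=(x+y)/2$ and $h=x-y$, so that the generator is $2\Delta_h+\frac12\Delta_z$. Let $\zeta(r)=\log(\delta/r)-\frac12(1-r^2/\delta^2)$ for $r\leq\delta$, and $\zeta(r)=0$ otherwise. Then $\zeta\geq0$ is $C^1$, $\int\zeta(|h|)\ud h\leq C\delta^2$, and $\Delta\zeta(|h|)=2\delta^{-2}\one\{|h|<\delta\}$ for $h\neq0$. Dynkin's formula for $f=\ph(z)\zeta(|h|\vee\eps)$ reads
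\[ \zeta(\eps)\E[\ph(Z_\sigma);\sigma<\tau]+\E[f_\tau;\tau\leq\sigma]=f(x,y)+\E\int_0^{\sigma\wedge\tau}\Bigl(\frac{4\ph}{\delta^2}\one\{|h|<\delta\}+\frac{\zeta\Delta\ph}{2}\Bigr)\ud s ,\]
where $f_\tau$ is the value of $f$ at time $\tau$. Integrate against the initial measure and drop the second term on the left. Since $\zeta(\eps)\sim\log(1/\eps)$, this gives~(i).

For (ii) we may assume that the support of $\ph$ is at distance more than $\delta$ from $J$, so that $f_\tau=0$. Points are polar, so the occupation density up to $\sigma\wedge\tau$ increases to $u(x)u(y)$ as $\eps\to0$. Now let $\delta\to0$.
\end{proof}

\section{Estimates uniform in the volume}
\label{sec:apriori}

This section applies both to the particle system with small $\eps$ and to a stationary solution, for which we put $\eps=0$. Set
\[ t_\eps:=\eps^{5/2},\qquad\bar N:=2+\E\sum_{x_j\in[0,1]^2}(1+a_j(1))<\infty. \]

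\begin{proposition}
\label{prop:apriori}
There is a random variable $M\in[2,\infty]$ such that
\begin{equation}
\label{eq:A}
u_t(x)\leq Ct^{-1/3}\log^3\frac{M+|x|}{t}\quad\text{for all $x$ and all positive }t\in[t_\eps,1],
\end{equation}
and $\Pr(m<M<\infty)\leq C/m$ for $m\geq\bar N^C$.
\begin{itemize}
\item[(i)] For the particle system, $\{M=\infty\}=\{K_{t_\eps/2}=\emptyset\}$ has probability at most $e^{-c/\eps}$, and $\bar N\leq C$. The mean number per unit area of nucleations whose older particle is deposited by time $t$ is at most $C(t^{1/4}+\eps^{1/2})$.
\item[(ii)] For a stationary solution, $M<\infty$ and $a_j(t)+t\dot a_j(t)\leq Ct^{2/3}\log^3((M+|x_j|)/t)$.
\end{itemize}
\end{proposition}

We need to know that islands appear, and that they grow.

\begin{lemma}
\label{lem:holes}
For positive $t\in[t_\eps,1]$, the probability that $K_{t/2}$ misses each of $k$ given disjoint discs of radius $\ell=t^{-1/6}$ is at most $e^{-ck}$.
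\end{lemma}
\begin{proof}
For a solution, argue as for~\eqref{eq:void}. For the particle system, cut $[0,t/2]$ into slots of length $\ell^2/D\ll t$. The number of particles deposited in the central half of a disc during the first half of a slot is Poisson, with mean of order $\lambda\ell^4/D\leq1$. Two such particles meet within the slot, before leaving the disc, with probability at least $c/\log(\ell/\eps)$. If they do, then one of them has stopped in the disc, which therefore meets $K_{t/2}$. These events are independent over discs and slots. For each disc their probabilities sum to at least $ct\ell^6\lambda^2/(D\log(1/\eps))\geq c$.
\end{proof}

\begin{lemma}
\label{lem:growth}
Let $y\in K_s$ be $\cF_s$-measurable and let $r>0$ be small. With conditional probability at least $1-Ce^{-c/r}$, at time $s+Cr^{1/10}$ the disc $B(y,Cr^{1/10})$ meets either an island of radius at least $r$, or more than $r^{-1/2}$ halos.
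\end{lemma}
\begin{proof}
We describe one doubling step. Suppose that $B(y,r)\subseteq K_s$ with $r\geq\eps/2$, and put $\rho=r^{1/10}$. Consider the particles deposited in $B(y,\rho)$ during $(s,s+\rho/2]$ whose uniform variable is at most $r^{1/2}$, and whose free path hits $B(y,r)$ by time $s+\rho$ without leaving $B(y,2\rho)$. Their number is Poisson with mean at least $c\lambda\rho^3r^{1/2}/\log(1/r)\geq2\lambda r$. So their total area is at least $r$, except with probability $e^{-c\lambda r}\leq e^{-c'/r}$.

Suppose that at most $r^{-1/2}$ halos meet $B(y,2\rho)$ at time $s+\rho$. Then each of these particles joins an island whose disc meets $B(y,2\rho)$, and one such island has area at least $r^{3/2}\geq\pi(2r)^2$. It contains a disc of radius $2r$ centred within $3\rho$ of $y$. For a solution the same conclusion holds surely, since $\nu_t(B(y,2\rho))\geq c\rho^2/\log(1/r)$ for $t\geq s$.

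Apply this step to the radii $2^{-i}r,\ldots,r/2$, starting from a disc inside an island that contains $y$. The times, distances and error probabilities sum as claimed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
For $\eps>0$, Lemma~\ref{lem:holes} gives $\Pr(K_{t_\eps/2}=\emptyset)\leq e^{-c/\eps}$. We set $M=\infty$ on this event and work on its complement.

Call $x$ \emph{$k$-good} at time $t$ if $B(x,kt^{-1/6})$ meets an island of radius at least $e^{-k}$. By stationarity, the mean number of halos that meet this disc is at most $C\bar Nk^2t^{-1/3}$. Apply Lemma~\ref{lem:holes} in the disc of half the radius (unless it covers the torus), then Lemma~\ref{lem:growth} from time $t/2$, and then Markov's inequality. For a large constant $C_0$ and $k\geq C_0\log(\bar N/t)$, the probability that $x$ is not $k$-good is at most
\[ e^{-ck^2}+Ce^{-ce^k}+C\bar Nk^2t^{-1/3}e^{-k/2}\leq Ce^{-k/3}. \]
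Take $m\geq\bar N^{C_0}$ and $k(x)=10\log(mt^{-C_0}+|x|)$. With probability at least $1-C/m$, every $x\in\Z^2$ is $k(x)$-good at every $t$ in a dyadic sequence, started from $t_\eps$ if $\eps>0$.

On this event fix such a $t$ and a point $y$, and put $k=k(y)$ and $\ell=kt^{-1/6}$. From $y$, the motion $X$ hits $K_t$ before leaving $B(y,6\ell)$ with probability at least $c/k$. So $f(y)=\E_y[\tau_{K_t}\wedge T]$ satisfies $f(y)\leq9\ell^2+(1-c/k)\sup_{B(y,6\ell)}f$. For $C_0$ large, the function $V=t^{-1/3}k(\cdot)^3$ is at most $(1+c/(2k))V(y)$ on $B(y,6\ell)$. Evaluating at a maximum point of $f/V$ gives $f\leq(18/c)V$. Let $T\to\infty$. Since $u_t$ decreases in $t$, we obtain~\eqref{eq:A} with $m$ in place of $M$. Let $M$ be the least $m\geq2$ for which this bound holds.

For (i), the nucleations whose older particle is deposited in $(t,2t]$ are among the pairs counted by $\cN_{K_t}$. By Lemma~\ref{lem:pairs}(i) and~\eqref{eq:A}, their mean number per unit area on $\{M<\infty\}$ is at most $Ct^{1/3}\log^6(\bar N/t)$. Particles deposited before $t_\eps$, or on $\{M=\infty\}$, contribute at most $\lambda(t_\eps+e^{-c/\eps})\leq C\eps^{1/2}$. The mean area per unit area is at most one. Summing over dyadic $t$ gives $\bar N\leq C\log^6\bar N$, so $\bar N\leq C$, and (i) follows.

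For (ii), \eqref{eq:flux-bound} and~\eqref{eq:A} give $\dot a_j\leq Ct^{-1/3}(a_j+\log^3((M+|x_j|)/t))$. Apply Gronwall's inequality.
\end{proof}

\section{Limit points of the particle system}
\label{sec:limit}

\begin{proposition}
\label{prop:limit}
Along any sequence $\eps\to0$ the particle histories are tight, and every limit point is a stationary solution. Along a convergent subsequence, the mean number of islands per unit area at each time converges to that of the limit.
\end{proposition}
\begin{proof}
\emph{Step 1: strays.} Call a particle a \emph{stray} if it is deposited before $t_\eps$, moves for longer than $\eps^3$, or travels further than $\eps^{-0.45}$. With probability $1-O(\eps^3)$ we have $M\leq\eps^{-3}$, and then $u_{t_\eps}\leq\eps^{-0.84}$ on $B(0,\eps^{-0.45})$. A particle deposited at time $t$ stops no later than its free path hits $K_t$. By Lemma~\ref{lem:screening}, the mean number of strays per unit area is therefore $O(\lambda t_\eps+\lambda\eps^3)=O(\eps^{1/2})$. By stationarity, with probability tending to one no stray stops in a given bounded set.

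\emph{Step 2: tightness.} Let $\Xi^\eps$ put mass $\pi\eps^2$ at the place and time at which each particle stops. By~\eqref{eq:travel} and~\eqref{eq:A}, the part due to strays, and to particles that travel further than $\rho_0$, has mean at most $C\rho_0^{-2}+o(1)$ per unit area. Apply the Hardy--Littlewood maximal inequality to this part, and the law of large numbers to the depositions. We find that for each $\eta>0$ there is $\rho_0\geq1$ such that, for small $\eps$, with probability at least $1-\eta$,
\begin{equation}
\label{eq:mass}
\Xi^\eps(B(x,\rho)\times I)\leq\pi(\rho+\rho_0)^2|I|+\eta(1+|x|+\rho)^2
\end{equation}
for all $x$, $\rho$, and intervals $I\subseteq[0,1]$.

An island gains area only from its halo. So for $t'=t+1/20$ and small $\eta$, \eqref{eq:mass} gives $a_j(t')\leq2a_j(t)+C(\rho_0^2+\eta|x_j|^2)$. After twenty steps we see that $\sup_j(r_j(1)-|x_j|/4)^+$ is tight. Then~\eqref{eq:mass} shows that the areas of the islands near any bounded set are asymptotically equicontinuous. With Proposition~\ref{prop:apriori}(i), this proves tightness.

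Pass to a subsequence and a Skorokhod representation in which the histories, the last supremum, $M$ and $\Xi^\eps$ all converge. We now mark particle quantities by $\eps$. The limit is stationary, has finite $\bar N$, has continuous areas with $a_j(\beta_j)=0$, and has no births at time zero.

For each $t>0$ we have $u_t^\eps\to u_t$ away from the centres. Indeed, for the motion killed also on leaving a large disc, this follows by enlarging and shrinking the finitely many islands involved, since points are polar. The effect of this killing is uniformly small by~\eqref{eq:travel} and~\eqref{eq:A}. By~\eqref{eq:flux}, also $\nu_t^\eps\to\nu_t$ vaguely.

\emph{Step 3: upper bound on the intensity.} Let $\cN(\ph;s,t)$ be the sum of $\ph(x_j)$ over the limiting births in $(s,t]$. We take $0<s<t$ outside the countable set of fixed atoms. By Step~1, we may date each nucleation by the deposition of its older particle. Those dated in $(s,t]$ are counted by $\cN_{K_s^\eps}$. Let $H\geq0$ be a bounded continuous function of the history up to time $s$. Use Lemma~\ref{lem:pairs}(i) given $\cF_s$, and let $\eps\to0$ and then $\delta\to0$. With the uniform integrability supplied by~\eqref{eq:A}, we get $\E[H\cN(\ph;s,t)]\leq(t-s)\E[H\int\ph u_s^2]$. Since $u$ is monotone in time, subdivision yields
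\begin{equation}
\label{eq:upper}
\E[H\cN(\ph;s,t)]\leq\E\Bigl[H\int_s^t\!\!\int\ph u_r^2\ud x\ud r\Bigr].
\end{equation}
For $H=1$, the right-hand side also bounds the upper limit of the means in the particle system.

Different nucleations use disjoint pairs. So by the Mecke formula two births in a bounded set during $(s,t]$ have probability $O((t-s)^2)$, for $s$ bounded away from zero. Hence birth times are distinct. By~\eqref{eq:upper}, each birth lies outside $K_{\beta_j}$ and differs from all earlier centres.

\emph{Step 4: growth.} Just after $\beta_j$, a small disc about $x_j$ meets no other island and boundedly many halos. Lemma~\ref{lem:growth}, with $r\to0$, shows that $a_j(t)>0$ for $t>\beta_j$.

Move the mass of each particle, deposited at time $t$ say, to time $t$ and to the point where its free path hits $K_{t-}^\eps$. The new measure has compensator $\nu_t^\eps\ud t$ and atoms of size $\pi\eps^2$, so it converges to $\nu_t\ud t$. We check that $\Xi^\eps$ has the same limit, on a bounded region. Discard the strays, the particles whose free path travels further than $\rho_0$ before hitting $K_{t-}^\eps$, and those deposited within time $\eps^3$ of a nearby birth. These have mass $O(\rho_0^{-2})+o(1)$. Discard also those that pass within $2r$ of the centre of an island of radius less than $r$. Their mass tends to zero with $r$, for fixed $\rho_0$. By equicontinuity, each remaining particle stops within distance $o(1)$ of a disc of $K_{t-}^\eps$ of radius at least $r$. From its first such approach, its free path hits that disc after moving a distance $o(1)$, in probability. So $\Xi^\eps\to\nu_t\ud t$.

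Reveal each uniform variable at the moment of capture. Then the area gained by island $j$, minus the integral of $w_j^\eps$ over the captures, is a martingale with variance $O(\eps^2)$. The $w_j^\eps$ converge locally uniformly in space and time away from the centres, which carry no mass under $\nu_t$. This proves (G).

\emph{Step 5: lower bound on the intensity.} Fix $\rho$ and $\delta\in(0,1/2)$. Let $J_r$ be the union of $B(0,\rho)^{\rm c}$ with the closed squares of the $\delta$-grid that come within $\delta$ of $K_{r-}^\eps$. Count, with weight $\ph$, the pairs whose older member is deposited at some $r\in(s,t]$ and which meet before hitting $J_r$. Given $\cF_s$, the mean count is the mean of $\int_s^tI_\eps(J_r,\ph)\ud r$. There are finitely many possible sets $J_r$, so Lemma~\ref{lem:pairs}(ii) applies uniformly.

Discard a pair if it meets after time $r+\eps^3$, or if a third particle is deposited in $B(0,2\eps^{-0.45})$ within time $2\eps^3$ of $r$. Bounding $J_r$ below by $B(0,\rho)^{\rm c}$, we see that the mean number discarded is $O(\eps^{0.1})$. The remaining pairs are disjoint, so their number has a bounded second moment. Each of them nucleates unless one of its members stops earlier. That requires either a nucleation of a stray in $B(0,\rho+1)$, or the growth of a nearby radius by $\delta$ within time $\eps^3$. The probability that either ever occurs tends to zero.

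Let $\eps\to0$, then $\delta\to0$ and $\rho\to\infty$. We obtain the reverse of~\eqref{eq:upper}, which proves (N). The convergence of means follows from Step~3, Fatou's lemma, and Proposition~\ref{prop:apriori}(i).
\end{proof}

\section{Coupling and uniqueness}
\label{sec:coupling}

Let $\omega$ and $\omega'$ be two stationary solutions, with primes marking the quantities of the second. We will couple them so that they nearly coincide on a large disc.

Give each birth $(x,t)$ an independent height, uniform on $[0,u_t(x)^2]$, and fill the region above the graph of $u^2$ with independent Poisson points. The resulting point process $\Pi$ has Lebesgue measure as its compensator, and so is Poisson in the enlarged filtration (cf.~\cite{bm}). The births are the points $(x,t,h)$ of $\Pi$ with $h\leq u_t(x)^2$. We say that $\Pi$ \emph{drives} the solution.

Put $Q=4^6$ and $\cT=\{Q^{-k}:k\geq0\}$. A \emph{block} is an interval $(t,Qt]$ with $t\in\cT$ and $t<1$. Let $p\geq2$ be a constant, to be chosen later. Let $t_*\in\cT$ be small, depending on $p$ and the two solutions. Define
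\[ n_t:=\log\frac1{t\wedge t_*},\qquad\ell_t:=n_t^2t^{-1/6},\qquad P_t:=n_t^p,\qquad\Lambda_t:=n_t^{3p+20}\ell_t .\]
Then $\Lambda_{Qt}\leq\Lambda_t/4$ and $\ell_t\leq5\ell_{Qt}$. The event $\{M\leq1/t_*\}$ has probability $1-O(t_*)$. On this event, by Proposition~\ref{prop:apriori}, for all $t\in(0,1]$,
\begin{equation}
\label{eq:good}
u_t\leq\ell_t^2\text{ on }B(0,e^{n_t}),\quad\text{and}\quad a_j\leq t\ell_t^2,\ \ \dot a_j\leq\ell_t^2\text{ if the halo of $j$ meets this disc.}
\end{equation}
The births there are then among the \emph{candidates}, the points $(x,t,h)$ of $\Pi$ with $h\leq\ell_t^4$. The candidates up to time $t$ have spatial density at most $Cn_t^{12}\ell_t^{-2}$.

Call island $j$ \emph{isolated} if $r_j\leq r_0$, a small absolute constant, and no other halo meets $B(x_j,2)$. An island that is isolated was so at all earlier times. The mean number of pairs of candidates in $B(0,11\Lambda_t)\times(0,Qt]$ within distance $4$ is at most $t^{1/4}$ for $t\leq t_*$. So with probability $1-O(t_*^{1/4})$ we have~\eqref{eq:good} and
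\begin{equation}
\label{eq:isolated}
\text{at each time $t\leq t_*$, all islands whose halos meet $B(0,10\Lambda_t)$ are isolated.}
\end{equation}

For an isolated island, let $b_j:=a_j\log(e\pi/a_j)$, and let $\bar u_j$ be the mean of $u_t$ on $\partial B(x_j,1)$.

\begin{lemma}
\label{lem:isolated}
While $j$ is isolated, (G) takes the form
\begin{equation}
\label{eq:b}
\dot b_j=4\pi\bar u_j+\pi-a_j .
\end{equation}
Suppose that $j$ belongs to two histories obeying (G), has the same area in both at time $s\geq\beta_j$, and is isolated in both at time $t>s$. Let $V=\int_s^t\sup_{\partial B(x_j,1)}|u_{s'}-u'_{s'}|\ud s'$, and let $r$ be the smaller of its two radii at time $t$. Then $|a_j(t)-a_j'(t)|\leq4\pi V$, and
\[ |u_t-u_t'|\leq\frac{C}{\log(1/r)}\,\frac{V}{t-s}\quad\text{on }B_j(t)\cup B_j'(t). \]
\end{lemma}
\begin{proof}
Drop the index $j$. The function $f=u_t+(|\cdot-x|^2-r^2)/4$ is positive and harmonic in the annulus $r<|y-x|<2$, and vanishes on the inner circle. By~\eqref{eq:flux}, its mean on the unit circle is $\dot a\log(1/r)/(2\pi)$. This gives~\eqref{eq:b}. By Harnack's inequality on the unit circle and the maximum principle, $u_t(y)\leq C\dot a\log(|y-x|/r)$ for $r\leq|y-x|\leq1$.

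As $a-a'$ has the sign of $b-b'$, \eqref{eq:b} gives $|a-a'|\leq|b-b'|\leq4\pi V$. It also shows that $\dot b$ is non-increasing, so that $b(t)\geq(t-s)\dot b(t)$. Suppose that $a<a'$ at time $t$. On $B'$ we have $u_t'=0$ and
\[ u_t\leq C\dot a\log\frac{a'}a\leq\frac{C\dot b}{\log(1/r)}\,\frac{b'-b}{b}\leq\frac{C}{\log(1/r)}\,\frac{V}{t-s}. \qedhere\]
\end{proof}

\begin{lemma}
\label{lem:cone}
Let $0\leq t'<t\leq t_*$, $P\geq1$, and $O_s=B(z,P\ell_s+3)$. Suppose that $u_s,u_s'\leq\ell_s^2$ on $O_s$ for $s\leq t$. Suppose also that, for $s\in(t',t]$, the two histories have the same births in $O_s\times(0,s)$, and all islands meeting $O_s$ at time $s$ are isolated. Then for all $s\leq t$,
\[ |u_s-u_s'|\leq C\ell_s^2\bigl(e^{-c_0P}+(t'/s)^{1/7}\bigr)\quad\text{on }B(z,1). \]
\end{lemma}
\begin{proof}
Let $Y_s=\sup_{y\in O_s}e^{-c_0|y-z|/\ell_s}|u_s-u_s'|(y)$, so $Y_s\leq\ell_s^2$. The function $u_s-u_s'$ is harmonic off $K_s\cup K_s'$. For $s>t'$, stop $X$ on this set or on $\partial B(z,P\ell_s)$. If $r_0$ is small enough, Lemmas~\ref{lem:screening} and~\ref{lem:isolated} give
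\[ Y_s\leq2\ell_s^2e^{-c_0P}+\frac14\sup_{s'<s}\frac1{s-s'}\int_{s'}^sY_r\ud r .\]
The average of $r^{-1/2}$ over $[s',s]$ is at most $2s^{-1/2}$. So $S=\sup_{r\leq s}r^{1/2}Y_r$ satisfies $S\leq (t')^{1/2}\ell_{t'}^2+2s^{1/2}\ell_s^2e^{-c_0P}+S/2$. The claim follows because $s^{1/2-1/7}\ell_s^2$ is increasing.
\end{proof}

Let $\cA_t$ be the event that the two histories have the same births in $B(0,\Lambda_t)\times(0,t]$. Suppose that one Poisson process drives both, in a common filtration, during a block $(t,Qt]$. A \emph{discrepancy} is a birth of just one of them. A discrepancy $(z,s)$ in the block, with $|z|\leq\Lambda_t/2$, is \emph{spontaneous} if there is none in $B(z,2P_t\ell_t)\times(t,s)$.

\begin{lemma}
\label{lem:block}
For each $\eta>0$, the following holds outside an event of probability at most $n_t^{C(p)}\eta+e^{-n_t}$. If both histories satisfy~\eqref{eq:good}, and $|u_s-u_s'|(z)\leq\eta\ell_t^2$ at every spontaneous discrepancy $(z,s)$, then there is no discrepancy in $B(0,\Lambda_t/3)\times(t,Qt]$.
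\end{lemma}
\begin{proof}
Under the hypotheses, a spontaneous discrepancy is a point of $\Pi$ in the predictable set where $|z|\leq\Lambda_t/2$, the height lies between $u^2$ and $u'^2$, and $|u^2-u'^2|\leq2\eta\ell_t^4$. Within the block this set has measure at most $n_t^{C(p)}\eta$.

If there is no spontaneous discrepancy, trace any discrepancy in $B(0,\Lambda_t/3)$ backwards until we leave $B(0,\Lambda_t/2)$. This gives a time-ordered chain of candidates with $m=\lfloor n_t^{2p+20}/12\rfloor$ steps, each of length at most $2P_t\ell_t$. The mean number of such chains is at most $n_t^{C(p)}(Cn_t^{12}P_t^2)^m/m!\leq e^{-n_t}$.
\end{proof}

\begin{proposition}
\label{prop:early}
Let $t'<t''\leq t_*$, with $t'\in\cT\cup\{0\}$ and $t''\in\cT$. Suppose that the two solutions are driven by the same Poisson process after $t''$. Outside an event of probability at most
\begin{equation}
\label{eq:early-error}
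Ct_*^{1/4}+n_{t''}^{C(p)}(t'/t'')^{1/7},
\end{equation}
if $\cA_t$ holds for all $t\in\cT\cap[t',t'']$, then it holds for all $t\in\cT\cap[t',t_*]$, and the areas at time $t_*$ of the islands in $B(0,\Lambda_{t_*})$ differ by at most $e^{-c_0P_{t_*}}+(t'/t_*)^{1/7}$.
\end{proposition}
\begin{proof}
Assume~\eqref{eq:good} and~\eqref{eq:isolated}, and use induction over blocks. Let $(z,s)$ be a spontaneous discrepancy in $(t,Qt]$, and take $P=P_t$ in Lemma~\ref{lem:cone}. For $r\in(t,s]$ we have $O_r\subseteq B(z,2P\ell_t)$, where the births agree. For $r\in(\tau/Q,\tau]$ with $\tau\in\cT$ and $\tau\leq t$, we have $O_r\subseteq B(0,\Lambda_\tau)$. So Lemma~\ref{lem:cone} applies, and we can use Lemma~\ref{lem:block} with $\eta=C(e^{-c_0P_t}+(t'/t)^{1/7})$. This gives $\cA_{Qt}$, and the errors sum to at most~\eqref{eq:early-error}.

In the last block there is no discrepancy within $2P_t\ell_t$ of $B(0,\Lambda_{t_*})$. So Lemma~\ref{lem:cone} applies at each centre in that disc, and Lemma~\ref{lem:isolated} bounds the difference of areas.
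\end{proof}

The next proposition starts the coupling, and the one after it carries the coupling from $t_*$ to time one. They are proved in~\S\ref{sec:memory} and~\S\ref{sec:contact}. Note that $\Lambda_t$ does not depend on $t_*$ when $t\leq t_*$.

\begin{proposition}
\label{prop:memory}
For each $p$ and $\kappa_1>0$ there is $\kappa_2>0$ with the following property. Let $t_1<t_2<t_3$ lie in $\cT$, with $t_2/t_1\asymp\log^{\kappa_2}(1/t_1)$ and $t_3/t_2\asymp\log^{\kappa_1}(1/t_1)$. As $t_1\to0$, the total variation distance between the laws of the births of $\omega$ and of $\omega'$ in
\[ \cC:=\bigcup_{t\in\cT\cap[t_2,t_3]}B(0,\Lambda_t)\times(0,t] \]
tends to zero.
\end{proposition}

\begin{proposition}
\label{prop:contact}
There are constants $p_0,c_1>0$, independent of $p$, with the following property. Write $n=n_{t_*}$ and $P=n^p$. Under any coupling, with probability tending to one as $t_*\to0$, uniformly in the coupling, the following holds for all blocks $(t,Qt]$ with $t\geq t_*$, all $s$ in the block, all $|z|\leq\Lambda_t/2$, and all $\eta\geq0$.

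Suppose that the solutions have the same births in $B(z,2P\ell_t)\times(0,s)$, and that the areas of these islands at time $t$ differ by at most $\eta$. Put $\eta^+=\exp(n^{p_0})(\eta+e^{-c_1P})$. Then $|a_j(s)-a_j'(s)|\leq\eta^+$ whenever $|x_j-z|\leq\ell_t$. If $(z,s)$ is a birth of either solution, then also $|u_s-u_s'|(z)\leq\eta^+$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=p_0+2$. Choose $\kappa_1$ so large that the second term of~\eqref{eq:early-error}, with $(t',t'')=(t_2,t_3)$, tends to zero with $t_1$. Fix $t_*$, and take $t_1$ much smaller. By Proposition~\ref{prop:memory}, we can couple the solutions up to time $t_3$ so that their births in $\cC$ agree with probability close to one.

Now take an independent Poisson process $\Pi$ after time $t_3$. Sample the two futures conditionally independently, each from its law given its own past and the driving process $\Pi$. This is the Yamada--Watanabe coupling. For either solution, the conditional law of the history up to time $s$ depends on $\Pi$ only through its points up to time $s$. Hence $\Pi$ is Poisson in the joint filtration.

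By Proposition~\ref{prop:early}, with probability $1-O(t_*^{1/4})$ the event $\cA_{t_*}$ holds and the areas in $B(0,\Lambda_{t_*})$ differ by at most $2e^{-c_0P}$. Suppose that $\cA_t$ holds for some $t\geq t_*$, with areas differing by at most $\eta$. By Proposition~\ref{prop:contact} and Lemma~\ref{lem:block}, there is no discrepancy in $B(0,\Lambda_t/3)$ during the next block, except with probability $n^{C(p)}\eta^++e^{-n}$. Then $\cA_{Qt}$ holds. By Proposition~\ref{prop:contact} again, the areas in $B(0,\Lambda_{Qt})$ differ by at most $\eta^+$ throughout the block.

There are at most $n$ blocks, and $P=n^{p_0+2}$, so all the values of $\eta$ are at most $e^{-cP}$. Before time $t_*$, all the areas concerned are small by~\eqref{eq:good}. Thus, with probability tending to one as $t_*\to0$, the solutions have the same births in $B(0,\Lambda_1)$ and uniformly close areas there. Since $\Lambda_1\to\infty$, their laws are equal.

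Existence and part~(ii) now follow from Proposition~\ref{prop:limit}, and rotation invariance follows from uniqueness. For ergodicity, let $H$ be a bounded function of the history up to time $s>0$, and set $F=H\,(\cN(\ph;s,t)-\int_s^t\!\int\ph u^2)$. This is square-integrable by~\eqref{eq:A}. Distant translates of $F$ are orthogonal, so their spatial averages tend to zero in $L^2$. Hence $\E[F;E]=0$ for every invariant event $E$. If $\Pr(E)>0$, the law conditioned on $E$ is therefore again that of a stationary solution, and uniqueness gives $\Pr(E)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:statistics}]
For bounded continuous $f$, let $F$ be the sum of $f(a_j(t),v_j(t))$ over the islands present at time $t$ with centres in $[0,1]^2$. The limiting centres form a non-empty stationary point process, by~\eqref{eq:void}, so their Voronoi cells are bounded. Hence $F$ is almost surely continuous. By the last statement of Proposition~\ref{prop:limit}, it is uniformly integrable over the particle systems.

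Let $m$ be the mean of $F$ for the stationary solution, and let $F_\rho$ be the average of the translates of $F$ over $B(0,\rho)$. By translation invariance on the torus,
\[ \limsup_{\eps\to0}\E\Bigl|L^{-2}\sum_jf(a^\eps_j(t),v^\eps_j(t))-m\Bigr|\leq\lim_{\eps\to0}\E|F^\eps_\rho-m|=\E|F_\rho-m| .\]
This tends to zero as $\rho\to\infty$, by the ergodic theorem. Taking $f=1$ and using (N) gives~(i). Hence $\bar v(t)\to1/\varrho(t)$. Also $\bar a(t)\to t/\varrho(t)$, since the particles still moving have negligible area. This gives the convergence in~(ii).

By~\eqref{eq:flux} and stationarity, $\nu_s$ has mean one per unit area, so the limiting islands have total area $t$ per unit area. The cells tile the plane. So both marginals have mean one.
\end{proof}

\section{Loss of memory at low coverage}
\label{sec:memory}

In this section we prove Proposition~\ref{prop:memory}. We take $t_*=t_3$ and write
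\[ n=\log(1/t_1),\qquad q=\log n,\qquad\xi_t^2=q\,(n/t)^{1/3},\qquad d=e^{-q^2}\xi_{t_1}. \]
Constants may depend on $p,\kappa_1,\kappa_2$. Note that $\xi_t^6/n=q^3/t$ and $\int_{t_1}^{t_3}\mathrm{d}t/t\leq Cq$. An event is \emph{negligible} if its probability is $O(n^{-k})$ for every $k$.

Let $\T$ be the torus obtained from the square $[-3\Lambda_{t_1},3\Lambda_{t_1}]^2$. A finite family of discs on $\T$ is \emph{admissible} if
\begin{itemize}
\item the areas are at most $t_1^{1/2}$, and the centres are at least $d$ apart;
\item the torsion function is at most $C_1\xi_{t_1}^2$, for a large absolute constant $C_1$;
\item each disc of radius $\xi_{t_1}/\sqrt n$ contains at most $2q^4$ centres.
\end{itemize}
From such a family we run an \emph{auxiliary process} on $\T$ during $[t_1,t_3]$. Areas evolve by~\eqref{eq:b}. Let $S_t$ be the set of points at distance at least $d$ from all centres. A point of $\Pi$ under the graph of $u_t^2$ is a birth if it lies over $S_{t-}$, and is \emph{rejected} otherwise. The birth intensity is thus $\alpha_t=u_t^2\one_{S_t}$.

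Since $u_t$ decreases, all radii stay below $t_1^{1/4}$ and all islands stay isolated. The system~\eqref{eq:b} has a continuous right-hand side, so it has a solution. This is unique by Lemma~\ref{lem:isolated} and the maximum principle. Let $\sigma$ be the first time at which $\sup u_t>2C_1\xi_t^2$, or some disc of radius $\xi_t/\sqrt n$ contains more than $3q^4$ centres.

\begin{lemma}
\label{lem:sharp}
\begin{itemize}
\item[(i)] Uniformly over admissible families, the event that $\sigma\leq t_3$ or some point is rejected is negligible.
\item[(ii)] Outside a negligible event, the discs of a stationary solution at time $t_1$ that are centred in the square form an admissible family, with $q^4$ in place of $2q^4$.
\end{itemize}
\end{lemma}
\begin{proof}
In both cases the mean number of points involved is at most $n^C$, and their intensity is bounded by a constant in space. As $d^2/|\T|\leq e^{-q^2}$, rejections and failures of separation are negligible.

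We claim that $u_t\leq4\xi_t^2$ outside a negligible event. In case (i) this is on $\T$, for any given $t\in[2t_1,t_3]$. In case (ii) it is on $B(0,5\Lambda_{t_1})$, for any given $t\in[n^{-41}t_1,t_1]$.

Put $\xi=\xi_t$ and $r=t$. For $s\in[t/2,3t/4]$, let $K_s^*$ be the union of $K_s$ with the discs of radius $r$ about all centres and rejected points. By~\eqref{eq:b}, an isolated island born by time $3t/4$ has radius at least $r$ at time $t$. So $K_{3t/4}^*\subseteq K_t$ in the region of interest, outside a negligible event. Fix $x$, and let $v_s$ and $G$ be the torsion function and Green function of $B(x,\xi)\setminus K_s^*$. Then $v_s\leq\xi^2/4$ and $v_s\leq u_s$.

Suppose that $v_s(x)>\xi^2/8$, and set $A=\{v_s\geq\xi^2/16\}\setminus B(x,r)$. Stopping $X$ when $v_s$ falls to $\xi^2/16$ shows that $\int_AG(x,y)\ud y\geq\xi^2/32$. The complement of the domain is a union of discs of radius $r$. Within distance $2r$ of it, comparison in an annulus gives $v_s\leq C\xi^2/n$. So for $y\in A$ the disc $B(y,2r)$ lies in the domain, and Harnack's inequality gives $v_s\geq c\xi^2$ on $B(y,r)$. The motion from $x$ hits $B(y,r)$ with probability at least $2\pi G(x,y)/\log(2\xi/r)$. Hence a new point at $y$ lowers $v_s(x)$ by at least $c\xi^2G(x,y)/n$.

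Such points arrive with intensity at least $c\xi^4$ on $A$. So $\E[v_s(x);v_s(x)>\xi^2/8]$ decays exponentially at rate at least $c\xi^6/n=cq^3/t$, and
\[ \Pr(v_{3t/4}(x)>\xi^2/8)\leq2e^{-cq^3}. \]
By Fubini's theorem, outside a negligible event the points $x$ in $\T$, or in $B(0,7\Lambda_{t_1})$, at which this occurs have total area at most $\xi^2$. From any other $x$, \eqref{eq:travel} shows that $X$ hits $K_t$ within distance $\xi$ with probability at least $1/2$.

From an arbitrary $y$, stop $X$ on a circle of random radius, chosen so that its position is uniform on $B(y,\xi)$. We see that $X$ hits $K_t$ within distance $2\xi$ with probability at least $1/3$. Each such trial takes mean time at most $\xi^2$, so $u_t\leq3\xi^2$ on $\T$. In case (ii) we stop the trials on leaving $B(0,6\Lambda_{t_1})$, which by~\eqref{eq:good} adds at most $\xi^2$. This proves the claim.

Apply the claim along a dyadic sequence of times. The births are then dominated by a Poisson process of intensity $C\xi_s^4$. In case (ii) we use the candidates before time $n^{-40}t_1$ instead. The mean number up to time $t$ in a disc of radius $2\xi_t/\sqrt n$ is at most $Cq^3$, so Poisson tails and a union bound give the bounds on the number of centres.

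Finally, in case (ii), the motion on $\T$ gets to distance $10\xi_{t_1}$ from the sides of the square before moving $100\xi_{t_1}$, with probability at least $c$. By~\eqref{eq:travel} it is then absorbed within distance $8\xi_{t_1}$ with probability at least $3/4$. This bounds the torsion function on $\T$, and fixes $C_1$.
\end{proof}

Next we add one island at $x$ at time $s$, and keep all other births unchanged. The extra island is either newborn, or an initial disc of area at most $t_1^{1/2}$ with $s=t_1$. Mark the new quantities by $+$. Write $G_t=G_{K_t}$ and $W_t(y)=(1+|y-x|/\xi_t)^{-7/2}$.

\begin{lemma}
\label{lem:one}
Let $s<t<\sigma\wedge t_3$ and $x\in S_t$. Then $u_t^+\leq2u_t$ on $S_t$, and $|u_t^+-u_t|\leq Cq^2n^{-1}\xi_t^2W_t$ off $B(x,d)$. If the extra island is newborn and $t\geq s(1+1/n)$, then off $B(x,d)$,
\begin{equation}
\label{eq:one}
u_t^+-u_t=-\frac{4\pi}{n}u_t(x)G_t(x,\cdot)+O(q^4n^{-2}\xi_t^2W_t).
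\end{equation}
\end{lemma}
\begin{proof}
Let $B$ be the extra disc at time $t$, with radius $r$, and let $\hat u_t=u_{K_t\cup B}$. By Lemma~\ref{lem:screening},
\[ 0\leq u_t-\hat u_t\leq Cq^2n^{-1}\xi_t^2W_t\quad\text{off }B(x,d/2). \]
The remainder $e_t=\hat u_t-u_t^+$ is due to the changes in the other radii. It is harmonic off $K_t\cup K_t^+$, vanishes on $B$, and satisfies $|e_t|\leq|u_t-u_t^+|$ on each $B_j\cup B_j^+$. Let $Y$ be the supremum of $|e_{s'}|/(\xi_{s'}^2W_{s'})$ over space and $s'\in[s,t]$. For $s'\leq t$ we have $\xi_{s'}^2W_{s'}\leq(t/s')^{11/12}\xi_t^2W_t$, and the average of $(t/s')^{11/12}$ over any interval ending at $t$ is at most $12$. Use Lemma~\ref{lem:isolated} on the discs, and Lemma~\ref{lem:screening} to pass to other points. This gives $Y\leq(C/n)(q^2/n+Y)$, so
\[ |e_t|\leq Cq^2n^{-2}\xi_t^2W_t .\]
The bound on $|u_t^+-u_t|$ follows.

From $y\in S_t$, the motion hits any given disc before moving distance $\xi_t/(2\sqrt n)$ with probability at most $\log(\xi_t/d)/\log(\xi_t/r_j)\leq Cq^2/n$. At most $3q^4$ discs are within reach. By~\eqref{eq:travel}, $u_t(y)\geq c\xi_t^2/n$, and so $u_t^+\leq u_t+|e_t|\leq2u_t$ on $S_t$.

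For a newborn island, comparison with the annulus of outer radius $d/2$ gives $cd^2\leq\dot b\leq C\xi_{t_1}^2$. If $t\geq s(1+1/n)$, it follows that $\log(1/r)=n/3+O(q^2)$, and so $\log(d/r)=n/2+O(q^2)$. The function $G_t(x,\cdot)-\frac1{2\pi}\log(d/|\cdot-x|)$ is harmonic in $B(x,d/2)$, and is $O(q^2)$ on the boundary by Lemma~\ref{lem:screening}. Hence $G_t(x,\cdot)=n/(4\pi)+O(q^2)$ on $\partial B$. There we also have $u_t-\hat u_t=u_t=u_t(x)(1+O(1/n))$, by Harnack's inequality. Both $u_t-\hat u_t$ and $G_t(x,\cdot)$ are harmonic off $K_t\cup B$ and vanish on $K_t$. By the maximum principle,
\[ u_t-\hat u_t=(4\pi/n)\,u_t(x)G_t(x,\cdot)\,(1+O(q^2/n))\quad\text{off }B,\]
and~\eqref{eq:one} follows.
\end{proof}

Here is the central estimate.

\begin{lemma}
\label{lem:energy}
Let $f$ be a function, with values in $[0,1]$, of the births of the auxiliary process in $B(0,\Lambda_{t_2})\times(t_1,t_3]$. If two admissible families differ by one disc, centred at $x$, then the corresponding means of $f$ differ by at most $n^2\Lambda_{t_2}^2/(\xi_{t_3}|x|)$.
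\end{lemma}
\begin{proof}
Run the process from the smaller family, and write $\E_s$ for conditional expectation given the births up to time $s$. Let $h_s=\E_sf$. For $s<\sigma$ and $y\in S_s$, let $F_s(y)$ be the change in $h_s$ caused by a birth at $(y,s)$. Put $F_s(y)=0$ otherwise. Let $T=\sigma\wedge t_3$.

\emph{Step 1: the kernel.} For $t<\sigma$ define
\[ k_t(x,y)=\frac{8\pi}{n}\sqrt{\alpha_t(x)}\,G_t(x,y)\sqrt{\alpha_t(y)}, \]
and put $k_t=0$ for $t\geq\sigma$. This is a positive semidefinite operator on $L^2(\T)$. Let
\[ \bar k_t(y)=q^Cn^{-1}\xi_t^4(1+|y|/\xi_t)^{-7/2}+n\xi_t^4\log(\xi_t/|y|)\one\{|y|<d\}. \]
Then
\begin{equation}
\label{eq:kbar}
\int(1+|y|/\xi_t)\bar k_t\ud y\leq\frac{q^C}t,\qquad\|(1+|y|/\xi_t)\bar k_t\|_{L^2}\leq\frac{q^C}{t\xi_t}.
\end{equation}
By Lemma~\ref{lem:screening}, $k_t(x,y)\leq\bar k_t(y-x)$. For an extra island at $x$, Lemma~\ref{lem:one} gives $\alpha_t^+\leq4\alpha_t$ and
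\begin{equation}
\label{eq:alpha}
|\alpha_t^+-\alpha_t|\leq\bar k_t(\cdot-x),\qquad\int_{S_t}\frac{(\alpha_t^+-\alpha_t)^2}{\alpha_t}\ud y\leq\frac{q^C}{nt}.
\end{equation}
When~\eqref{eq:one} applies, it also gives
\begin{equation}
\label{eq:alpha-fine}
|\alpha_t^+-\alpha_t+k_t(x,\cdot)|\leq n^{-1}\bar k_t(\cdot-x).
\end{equation}

\emph{Step 2: a backward equation.} Add an island at $(x,s)$. For $t\in[s,T]$, let $\cL_t$ be the density of the new law of the births in $(s,t]$ with respect to the old one. It is the stochastic exponential of the integral of $\alpha^+/\alpha-1$ against the compensated births, and it vanishes once $x\notin S_t$. By~\eqref{eq:alpha},
\begin{equation}
\label{eq:L}
\E_s(\cL_{t\wedge T}-1)^2\leq q^C/n .
\end{equation}
The change in $h_s$ is $\E_s[\cL_Th_T^+-h_T]=\E_s[\cL_T(h_T^+-h_T)]+\E_s[(\cL_T-1)h_T]$. The last term is the covariance of two martingales, and $h$ jumps by $F_{t-}(y)$ at a birth $(y,t)$ with $t\leq T$. So the change in $h_s$ equals
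\begin{equation}
\label{eq:backward}
\E_s[\cL_T(h_T^+-h_T)]+\E_s\int_s^T\!\!\int\cL_t\,(\alpha_t^+-\alpha_t)(y)\,F_t(y)\ud y\ud t .
\end{equation}
On $\{\sigma>t_3\}$, $h_T^+$ and $h_T$ are values of $f$. So the first term is at most $\one\{|x|\leq\Lambda_{t_2}\}+2(\E_s\one\{\sigma\leq t_3\})^{1/2}$ in modulus. The indicator is absent for an initial disc, which is not a birth.

\emph{Step 3: the energy estimate.} Let $m_t(y)=1+|y|/(n\xi_t)$. This increases in $t$, and
\begin{equation}
\label{eq:weight}
|m_t(x)/m_t(y)-1|\leq|x-y|/(n\xi_t).
\end{equation}
For a random field $U$ set $\|U\|=\sup_{t_1\leq t\leq t_3}(\E\int m_t^2U_t^2\ud y)^{1/2}$. Define
\[ Y_s=-\E_s\int_s^{t_3}k_tF_t\ud t,\qquad Z=F-Y. \]
All three fields have finite norm, and all vanish unless $s<\sigma$ and $x\in S_s$. In that case $F_s(x)$ is given by~\eqref{eq:backward}, in which we write
\[ \cL_t(\alpha_t^+-\alpha_t)=-k_t+\cL_t(\alpha_t^+-\alpha_t+k_t)-(\cL_t-1)k_t .\]
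The first term produces $Y$. For the others use the conditional Cauchy--Schwarz inequality with~\eqref{eq:L}, and then Young's inequality with~\eqref{eq:kbar} and~\eqref{eq:weight}. In the second term use~\eqref{eq:alpha} for $t<s(1+1/n)$, and~\eqref{eq:alpha-fine} afterwards. The first term of~\eqref{eq:backward} has norm at most $\Lambda_{t_2}^2/\xi_{t_3}$, by Lemma~\ref{lem:sharp}(i). We obtain
\begin{equation}
\label{eq:Z}
\|Z\|\leq\Lambda_{t_2}^2/\xi_{t_3}+q^Cn^{-1/2}\|F\| .
\end{equation}

Now $Y_t-\int_{t_1}^tk_rF_r\ud r$ is a martingale, $Y_{t_3}=0$, and $m_t$ increases. Hence
\[ \E\int m_s^2Y_s^2\ud y\leq-2\int_s^{t_3}\E\bigl\langle m_tY_t,\,(m_tk_tm_t^{-1})(m_tY_t+m_tZ_t)\bigr\rangle\ud t .\]
By~\eqref{eq:kbar} and~\eqref{eq:weight}, the operator $m_tk_tm_t^{-1}$ has norm at most $q^C/t$, and differs from $k_t$ by at most $q^C/(nt)$. Since $k_t$ is positive semidefinite, we may discard $\langle m_tY_t,k_tm_tY_t\rangle$. This leaves $\|Y\|^2\leq q^C(n^{-1}\|Y\|^2+\|Y\|\,\|Z\|)$. So $\|Y\|\leq q^C\|Z\|$, and $\|F\|\leq q^C\|Z\|$. As $q^Cn^{-1/2}\to0$, \eqref{eq:Z} gives
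\[ \|F\|\leq q^C\Lambda_{t_2}^2/\xi_{t_3}. \]

\emph{Step 4: the initial disc.} Apply~\eqref{eq:backward} to the disc in the statement. By~\eqref{eq:kbar} and~\eqref{eq:weight},
\[ \|\bar k_t(\cdot-x)/m_t\|_{L^2}\leq\frac{q^C}{t\xi_tm_t(x)}\leq\frac{q^Cn}{t|x|}. \]
So the second term of~\eqref{eq:backward} is at most $q^Cn\|F\|/|x|$. The first is smaller than any power of $1/n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:memory}]
Start an auxiliary process from the discs of $\omega$ in the square at time $t_1$, and drive it by the same Poisson process as $\omega$. Regard it as equal to $\omega$ before $t_1$. By Lemma~\ref{lem:sharp}, outside a negligible event it has no rejections, its islands are isolated, and $u_t\leq\ell_t^2$ up to time $t_3$. These are the only properties used in the proof of Proposition~\ref{prop:early}, which after time $t_1$ takes place inside $B(0,\Lambda_{t_1})$. (For islands older than $t_1$, Lemma~\ref{lem:isolated} is applied from time $t_1$.) Take $t'=0$, $t''=t_1$ and $t_*=t_3$ there. We conclude that $\omega$ and its auxiliary process have the same births in $\cC$ with probability tending to one. The same holds for $\omega'$.

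Take $\omega$ and $\omega'$ independent. By Lemma~\ref{lem:sharp}(ii) and a first-moment count of candidates, with probability tending to one the union of their initial families is admissible, has at most $n^{C(p)}$ discs, and has no centre within $n^{-5}t_1^{-1/6}$ of the origin. For large $\kappa_2$ this distance exceeds $\Lambda_{t_2}$, so $\cC$ contains no birth before $t_1$.

Pass from the first family to the union, and then to the second family, one disc at a time. Each intermediate family contains one of the two, and so is admissible. By Lemma~\ref{lem:energy}, the total variation distance between the births of the two auxiliary processes in $\cC$ is at most
\[ n^{C(p)}(t_1t_3/t_2^2)^{1/6}\asymp n^{C(p)+(\kappa_1-\kappa_2)/6}, \]
where the exponent $C(p)$ does not depend on $\kappa_1$ or $\kappa_2$. Choose $\kappa_2$ large.
\end{proof}

\section{Stability when islands touch}
\label{sec:contact}

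It remains to prove Proposition~\ref{prop:contact}. Now $n=\log(1/t_*)$. Constants do not depend on $p$, though how small $t_*$ must be does. All the islands concerned lie in $B_*=B(0,e^{n/5})$. Times exceeding one are read as one.

The \emph{clearance} of island $j$ is the distance from $x_j$ to the union of $K_{\beta_j}$ and the other centres born by time $2\beta_j$. Fix a power $\rho\geq n^{10}$ of $n$, to be chosen below, and put $\theta=\rho^{-10}$. Cut each block $(t,Qt]$, with $t\geq t_*$, into \emph{slices} of length $\theta^5t$ (the last may be shorter). An island is \emph{exceptional} for a slice if it is born by the end of the slice and one of the following holds: it was born before $\theta t$; its clearance is less than $\theta^2\ell_t$; or it was born in the slice, or less than $\theta^5t$ before it.

\begin{lemma}
\label{lem:regular}
With probability tending to one as $t_*\to0$, a stationary solution satisfies~\eqref{eq:good} and the following.
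\begin{itemize}
\item[(a)] The islands centred in $B_*$ are born after $t_*^2$, at times more than $t_*^4$ apart, and have clearance at least $t_*$.
\item[(b)] For $t\in\cT\cap[t_*^2,1]$, each disc of radius $\ell_t$ centred in $B(0,e^{n/2})$ contains at most $n^{13}$ centres at time $2Qt$.
\item[(c)] For each slice of each block $(t,Qt]$, each disc of radius $\rho\ell_t$ centred in $B(0,2\Lambda_t)$ contains at most $Cn^{14}$ exceptional islands.
\end{itemize}
\end{lemma}
\begin{proof}
The candidates counted in (b) are Poisson with mean $O(n^{12})$, so (b) follows by a union bound. The mean number of candidates in $B_*$ before $t_*^2$ is at most $n^Ce^{2n/5-2n/3}$. The mean number of later pairs within time $t_*^4$ is at most $n^Ce^{4n/5+4n/3-4n}$. Both tend to zero.

Call a birth \emph{$\delta$-close} if it lies within $\delta$ of the current set $K$. An island with clearance less than $\delta$ is either $\delta$-close, or within $\delta$ of a later $\delta$-close birth. With probability tending to one there are at most $e^{n/2}$ discs near $B_*$, and their radii are at most $n^2$. Also $\int_0^1\ell_s^4\ud s\leq Cn^8$. So the $t_*$-close births are points of $\Pi$ in a predictable set of measure at most $n^Ce^{-n/2}$. (Here and below, stop when the bounds in use first fail.) This proves~(a).

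For (c), work in a disc of radius $3\rho\ell_t$. The births before $\theta t$, the $\theta^2\ell_t$-close births before $2Qt$, and the recent births are points of $\Pi$ in predictable sets of measure at most
\[ C\rho^2n^{12}\theta^{1/3},\qquad C\rho^2n^{25}\theta^2,\qquad C\rho^2n^{12}\theta^5, \]
respectively. Each measure is at most one, so each set contains more than $n$ points with probability at most $1/n!$. By (b), a close birth accounts for at most $n^{13}$ islands. A union bound over polynomially many discs and slices gives (c).
\end{proof}

From now on both solutions satisfy Lemma~\ref{lem:regular}, and the argument is deterministic. Radii at time $t$ are at most $\ell_t$, so each point lies in at most $Cn^{13}$ halos.

\begin{lemma}
\label{lem:young}
Let $j$ have clearance at least $\delta\in[t_*,\ell_{\beta_j}]$, and let $s\leq\min(\beta_j,\delta^2/(4\ell_{\beta_j}^2))$. At age $s$, no other disc meets $B(x_j,\delta/2)$, and $a_j\geq n^{-15}\delta^2s/\log(e/s)$.
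\end{lemma}
\begin{proof}
By~\eqref{eq:good}, radii increase by at most $\ell_{\beta_j}\sqrt{s/\pi}<\delta/2$ in this time. While $r_j\leq\delta/4$, the flux onto $B_j$ is therefore at least $c\delta^2/\log(\delta/r_j)$. Island $j$ receives at least a fraction $cn^{-13}$ of it. Integrate.
\end{proof}

Fix the block and the point $z$ of Proposition~\ref{prop:contact}, and write $\ell=\ell_t$. Sums below run over the common islands centred in $B(z,2P\ell)$. We record some consequences of Lemma~\ref{lem:young}.

With $\delta=t_*$, it gives $t_*^3s/\log(e/s)\leq a_j\leq s/t_*$ at age $s\leq t_*^4$, and $a_j\geq t_*^8$ at greater ages. Put $r_*=t_*^5$. Then
\begin{equation}
\label{eq:tiny}
r_j\leq r_*\quad\text{implies}\quad K\cap B(x_j,2r_*)=B_j .
\end{equation}
Also $d_j:=|\log(a_j/a_j')|\leq Cn+\log\log(e/s)$ at age $s$. Call $j$ \emph{young} while its age is less than $e^{-P}$. If $j$ is not young then $d_j\leq Cn$, and hence
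\begin{equation}
\label{eq:dj}
d_j\leq Cn\,|a_j-a_j'|/(a_j\vee a_j').
\end{equation}
For young $j$ set $\gamma_j=0$ and $E_j=\ell^2$. Otherwise set
\[ \gamma_j=1+\frac{\dot a_j}{a_j\log(e\ell/r_j)}+\frac{\dot a_j'}{a_j'\log(e\ell/r_j')},\qquad E_j=\gamma_j|a_j-a_j'| .\]
The second term of $\gamma_j$ is the derivative of $-2\log\log(e\ell/r_j)$. So, over the block,
\begin{equation}
\label{eq:gamma}
\int\gamma_j\ud s\leq C\log P\leq n .
\end{equation}
If $j$ is present during a slice and exceptional for neither solution, then Lemma~\ref{lem:young} with $\delta=\theta^2\ell$ gives $a_j,a_j'\geq\theta^{10}t\ell^2$. Hence $\gamma_j\leq3\theta^{-10}/t$ in that slice.

\begin{lemma}
\label{lem:static}
Let $\cE_0(y)=\ell^2\exp(-c_0(P-|y-z|/\ell)^+)$. As long as the births in $B(z,2P\ell)$ agree,
\begin{align}
|u-u'|(y)&\leq n^{C}\sum_jE_j\,g((y-x_j)/\ell)+C\cE_0(y),\qquad y\in B(z,P\ell),\label{eq:static-u}\\
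|\dot a_i-\dot a_i'|&\leq n^{C_2}\Bigl(\sum_jE_je^{-c_0|x_i-x_j|/\ell}+\cE_0(x_i)\Bigr),\label{eq:static-a}
\end{align}
where $C$ and $C_2$ depend only on $\psi$.
\end{lemma}
\begin{proof}
Let $O=B(z,P\ell)$. By~\eqref{eq:flux}, $-\Delta(u-u')=\nu'$ on $O\setminus K$. Also $u-u'\leq0$ on $K$, and $u-u'\leq\ell^2$ on $\partial O$. So $u-u'\leq\sum f_j+C\cE_0$, where the sum is over $j$ with $r_j'>r_j$, and $f_j$ is the Green potential in $O\setminus K$ of the restriction of $\nu'$ to $B_j'$.

Choose $\kappa\in(1,2)$ with $\psi(\kappa)\geq1/2$. Then $\mu:=\nu'(B(x_j,\kappa r_j'))\leq Cn^{13}\dot a_j'$. In the annulus with radii $r_j'$ and $\kappa r_j'$, the function $u'+(|\cdot-x_j|^2-r_j'^2)/4$ is non-negative and subharmonic. It vanishes on the inner circle and has mean at most $\mu$ on the outer one. By comparison with its Poisson integral, it is at most $C\mu\,\mathrm{dist}(\cdot,B_j')/r_j'$ near the inner circle. By~\eqref{eq:flux-bound} for small discs, $\nu'$ has density at most $C\mu/r_j'$ on $\partial B_j'$. Inside $B_j'$ it is Lebesgue measure.

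So on $B_j'$ the measure $\nu'$ is dominated by a rotation-invariant measure of mass $C\mu$. The Green potential of the latter in the exterior of $B_j$ is at most $C\mu d_j$, and hence so is $f_j$. As $f_j$ is harmonic off $B_j'$, Lemma~\ref{lem:screening} gives
\[ f_j(y)\leq\frac{Cn^{13}\dot a_j'd_j}{\log(e\ell/r_j')}\,g((y-x_j)/\ell)\leq n^CE_j\,g((y-x_j)/\ell). \]
The last step uses~\eqref{eq:dj}, or $d_j\leq Cn\log(e\ell/r_j')$ if $j$ is young. By symmetry we have~\eqref{eq:static-u}.

Let $\cE(x_i)$ be the bracket in~\eqref{eq:static-a}. If $|x_i-z|>(P-6)\ell$, then~\eqref{eq:static-a} follows from~\eqref{eq:good}. Otherwise $B(x_i,6\ell)\subseteq O$. For $\ph$ supported in this disc, with $\|\Delta\ph\|_1\leq n^C$ and $\|\Delta\ph\|_\infty\leq e^{Cn}$, \eqref{eq:flux} and~\eqref{eq:static-u} give
\begin{equation}
\label{eq:test}
|\nu(\ph)-\nu'(\ph)|\leq n^C\cE(x_i),
\end{equation}
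because the logarithmic singularity of $g$ costs only a factor $Cn$.

Put $\chi_j=\psi(|\cdot-x_j|/(r_j\vee r_*))$ and $\tilde w_i=\chi_i\Psi(\sum_j\chi_j)$, where $\Psi$ is smooth on $[0,\infty)$ and equals $1/s$ for $s\geq1$. By~\eqref{eq:tiny}, $\tilde w_i=w_i$ on $K$. In two dimensions $\|\nabla\chi_j\|_2$ and $\|\Delta\chi_j\|_1$ do not depend on the radius. So~\eqref{eq:test} applies to $\tilde w_i$, and to $\chi_j$ and $\chi_j'$ when $|x_j-x_i|\leq4\ell$. Now
\[ |\dot a_i-\dot a_i'|\leq|\nu(\tilde w_i)-\nu'(\tilde w_i)|+C\sum_{j:|x_j-x_i|\leq4\ell}\nu'(|\chi_j-\chi_j'|). \]
Each $\chi_j-\chi_j'$ has constant sign. By~\eqref{eq:test}, we may therefore integrate it against the flux of the solution in which $j$ is larger, say the second. It vanishes unless $r_j'>r_*$, in which case $j$ is not young and $\log(e\ell/r_j')\leq Cn$. By~\eqref{eq:psi}, $\chi_j'-\chi_j\leq Cn^2d_j(\chi_j'+t_*^{20})$. Using~\eqref{eq:flux-bound} and~\eqref{eq:dj},
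\[ \nu'(\chi_j'-\chi_j)\leq Cn^2d_j(n^{13}\dot a_j'+t_*^{20}\ell^2)\leq n^CE_j .\]
This proves~\eqref{eq:static-a}.
\end{proof}

The rates $\gamma_j$ are unbounded, so we cannot apply Gronwall's inequality directly. But they have bounded integrals, and they are large only at the sparse exceptional islands. We absorb those islands into a moving weight.

\begin{proof}[Proof of Proposition~\ref{prop:contact}]
Put $C_3=C_2+14$ and choose $\rho=n^{C_3+16}$. On a slice that starts at time $s_0$, define
\[ \phi(x,s)=\frac{c_0|x-z|}{4\ell}+n^{C_3}\sum_{j\text{ exceptional}}\Bigl(1-\frac{|x-x_j|}{\rho\ell}\Bigr)^+\int_{s_0}^s\gamma_j ,\]
where `exceptional' refers to either solution, and $\gamma_j=0$ before $\beta_j$. By Lemma~\ref{lem:regular}(c) and~\eqref{eq:gamma}, the second term is at most $Cn^{C_3+15}$, and its gradient is at most $C/(n\ell)$. So $|\nabla\phi|\leq c_0/(2\ell)$, and Lemma~\ref{lem:regular}(b) gives
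\[ \sum_ie^{-\phi(x_i,s)}e^{-c_0|x_i-x_j|/\ell}\leq n^{14}e^{-\phi(x_j,s)} .\]
Let $V=\sum_ie^{-\phi(x_i,s)}|a_i-a_i'|$. By~\eqref{eq:static-a},
\[ \dot V\leq\sum_j\bigl(n^{C_3}\gamma_j-\partial_s\phi(x_j,s)\bigr)e^{-\phi(x_j,s)}|a_j-a_j'|+e^n\bigl(e^{-c_0P/4}+\#\{j\text{ young}\}\bigr). \]
The bracket in the sum is non-positive for exceptional $j$, and at most $3n^{C_3}\theta^{-10}/t$ for the others. There are at most $Cn^{13}P^2\leq e^n$ islands, and each is young for time at most $e^{-P}$.

Resetting $\phi$ at the end of a slice multiplies $V$ by at most $\exp(Cn^{C_3+15})$, and there are at most $Q\theta^{-5}$ slices. As $1/\theta$ is a fixed power of $n$, there is $p_0$, independent of $p$, such that
\[ \sum_ie^{-c_0|x_i-z|/(4\ell)}|a_i(s)-a_i'(s)|\leq\exp(n^{p_0-1})\bigl(\eta+e^{-c_0P/4}\bigr). \]
This gives the bound on areas, with $c_1=c_0/4$.

If $(z,s)$ is a birth, then by Lemma~\ref{lem:regular}(a) every common island has age at least $t_*^4$ and lies at distance at least $t_*$ from $z$. So none is young, $\gamma_j\leq e^{Cn}$, and $g((z-x_j)/\ell)\leq Cne^{-c_0|z-x_j|/\ell}$. The bound on $|u_s-u_s'|(z)$ now follows from~\eqref{eq:static-u}.
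\end{proof}

\end{document}
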